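\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pps}[thm]{Proposition}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\newtheorem{corl}[thml]{Corollary}
\newtheorem*{informal}{Theorem A}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}
\newtheorem{pbl}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\rH}{\widetilde{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fn}[1]{\mathrm{F}_{#1}}
\newcommand{\FP}[1]{\mathrm{FP}_{#1}}
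\newcommand{\gera}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diag}{diag}

\title[Finiteness lengths over arithmetic polynomial rings]{Finiteness lengths of special linear groups over some arithmetic polynomial rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a global field and an integer $n\geq 2$, we determine the finiteness length of $\SL_n(\OS[t])$ for all sufficiently large finite sets of places $S$: the group is of type $\Fn{n-2}$ but not of type $\FP{n-1}$. In particular, the upper bound found by Bux, Mohammadi and Wortman for $\SL_n(\Z[t])$ is attained, in every rank, once finitely many primes are inverted. The proof combines a stability argument, which shows that the complex of graded bases of $\OS[t]^n$ is highly acyclic, with Morse theory on that complex.
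\end{abstract}

\maketitle

\section{Introduction}

A group is of type $\Fn{m}$ if it has a classifying space with finite $m$-skeleton, and its \emph{finiteness length} $\phi$ is the supremum of such $m$. Thus $\phi\geq1$ means finite generation and $\phi\geq 2$ means finite presentability. Let $R$ be a finitely generated commutative ring. Santos Rego \cite{SR} showed that, under mild hypotheses, the finite presentability of a parabolic subgroup of an elementary Chevalley--Demazure group over $R$ is decided by a retract containing the Levi factor. This leaves the reductive groups themselves. Their finiteness lengths are known if $R$ is a ring of $S$-integers, but little is on record beyond generators and relators once $R$ has Krull dimension two. Here we treat the most basic rings of that dimension. Roughly speaking, we prove the following.

\begin{informal}
If $\OO$ is a ``large enough'' ring of $S$-integers in a global field, then $\phi(\SL_n(\OO[t]))=n-2$.
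\end{informal}

The exact formulation is in Section \ref{main}. We first describe the background and the geometric obstacle to be overcome.

\subsection{Generalities}
In characteristic zero, $\SL_n(\OS)$ is of type $\Fn{m}$ for all $m$ by Borel--Serre \cite{BS}. Function fields took much longer. Abels \cite{Abels} and Abramenko \cite{Abr} proved that $\phi(\SL_n(\F_q[t]))=n-2$ for $q$ large with respect to $n$, and Bux--Gramlich--Witzel \cite{BGW} removed the restriction on $q$. The Rank Theorem of Bux--K\"ohl--Witzel \cite{BKW} then gave $\phi(\SL_n(\OS))=(n-1)|S|-1$.

In Krull dimension two, the known results of higher degree are negative. The group $\SL_2(\Z[t])$ is not finitely generated \cite{GMV}, the group $\SL_3(\Z[t])$ is not finitely presented \cite{KM}, and Bux--Mohammadi--Wortman \cite{BMW} proved that $\SL_n(\Z[t])$ is not of type $\FP{n-1}$. One naturally asks whether this bound is sharp. However, the positive results in the literature stop, as far as we know, at finite generation \cite{Sus77} and finite presentability \cite{RS,KM}.

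The arithmetic methods break down for a clear reason. Let $\K$ be the field of fractions of $\OO$. The group $\SL_n(\OO[t])$ acts on the Bruhat--Tits building $X$ of $\SL_n(\K(\!(t^{-1})\!))$, which is not locally finite. By Soul\'e's theorem \cite{Soule}, the translates of a sector under $\SL_n(\K[t])$ cover $X$. Its translates under $\SL_n(\OO[t])$ only cover a subcomplex $Y$, which need not even be connected. So the global topology of $Y$ is unknown to begin with, and its links are no longer buildings.

\subsection{Links over a ring -- an example}
Take $n=3$ and a vertex of $Y$ far out in the direction of the highest root. The neighbours that are closer to the tip of the sector form a bipartite graph. Its vertices are the points $(x,y)\in\OO^2$ and the lines $x=\alpha y+\beta$ with $\alpha,\beta\in\OO$, and its edges record incidence. Over a field this is an open hemisphere in a projective plane. Over a ring, two points are usually not collinear. The graph is nevertheless connected, since one can move along lines of slopes $0$ and $1$. This is the geometric form of the identity $e_{13}(t^{a+b})=[e_{12}(t^a),e_{23}(t^b)]$, which makes the elementary subgroup finitely generated.

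For general $n$ we need the analogous complexes to be acyclic below their top dimension. Rather than analysing them one by one, we observe that their first non-zero homology is a finitely generated module which dies over $\K$. It therefore dies after inverting a single element of $\OO$.

\subsection{Main results}\label{main}

\begin{thml}[restated]\label{A}
Let $\K$ be a global field and let $n\geq2$. There is a finite set $S_0$ of places of $\K$ such that, for every finite set of places $S\supseteq S_0$, the groups $\SL_n(\OS[t])$ and $\GL_n(\OS[t])$ are of type $\Fn{n-2}$ but not of type $\FP{n-1}$.
\end{thml}

In contrast with the Rank Theorem, the answer depends neither on the characteristic nor on the number of places. The case of the rational numbers reads as follows.

\begin{corl}\label{B}
For every $n\geq 2$ there is an integer $N_0\geq1$ such that
\[
\phi\bigl(\SL_n(\Z[1/N][t])\bigr)=n-2\quad\text{for all positive multiples $N$ of $N_0$.}
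\]
\end{corl}

We stress that the ring $\Z[t]$ itself is \emph{not} covered, and that our proof gives no explicit $N_0$; see Section \ref{remarks}. In this respect Theorem \ref{A} is the two-dimensional counterpart of the theorem of Abels and Abramenko for large $q$.

The global half of the proof needs no largeness condition depending on $n$. Call $\OS$ \emph{admissible} if it is a principal ideal domain, $|S|\geq2$, and $S$ contains all archimedean places and at least one non-archimedean place. For instance, $\Z[1/N]$ is admissible for every $N>1$. The next result is a substitute for Soul\'e's theorem.

\begin{thml}\label{C}
If $\OO$ is admissible, then the complex $Y=Y(\OO[t]^n)$ of Definition \ref{defY} satisfies $\rH_j(Y;\Z)=0$ for all $j\leq n-3$.
\end{thml}

Several ideas are borrowed. The proof of Theorem \ref{C} is modelled on the stability arguments of van der Kallen \cite{vdK80} and Suslin \cite{Sus82}. The height function defined by a zonotope comes from \cite{BGW,BKW}, and the treatment of cells of constant height goes back to Bux--Wortman \cite{BW11} and Schulz \cite{Schulz}. The negative half of Theorem \ref{A} uses uniqueness of top-dimensional fillings, as in \cite{BW07,BMW}.

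\subsection{Structure of the paper}
Section \ref{prelim} collects the facts we quote and introduces $Y$. Section \ref{hemi} deals with the complexes that occur in its links. Theorem \ref{C} is proved in Section \ref{stab} and Theorem \ref{A} in Section \ref{proof}. Section \ref{remarks} lists what remains open.

\section{Preliminaries}\label{prelim}

\subsection{Terminology}
Throughout, $\OO=\OS\subset\K$ is admissible and $R=\OO[t]$. Every admissible ring is contained in admissible rings with arbitrarily large $S$, since enlarging $S$ replaces $\OO$ by an admissible ring $\OO[1/u]$.

Homology has integer coefficients. A complex is \emph{$d$-acyclic} if $\rH_j=0$ for $j\leq d$; the empty complex has $\rH_{-1}=\Z$. For a free module $P$ of finite rank, $B(P)$ is the simplicial complex whose simplices are the non-empty subsets of bases of $P$.

We use the following standard criterion; see \cite[Section 1]{Brown}. Its second part is Schanuel's lemma applied to the chain complex.

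\begin{lem}\label{brown}
Let $G$ act cocompactly on a $(j-1)$-acyclic complex $E$ with cell stabilizers of type $\Fn{n}$, where $0\leq j<n$. Then $G$ is of type $\FP{j}$. If $G$ is of type $\FP{j+1}$, then $\rH_j(E)$ is a finitely generated $\Z G$-module.
\end{lem}

\subsection{Rings of arithmetic type}
We quote three theorems.
\begin{enumerate}
\item[(S)] Finitely generated projective $R$-modules are free \cite{Ses}.
\item[(VL)] Let $A$ be a ring of $S'$-integers in a global field, where $|S'|\geq2$ and $S'$ contains a non-archimedean place, and let $I\neq 0$ be an ideal. Every matrix of $\SL_2(A)$ congruent to $1$ modulo $I^2$ is a product of elementary matrices with off-diagonal entries in $I$ \cite{Vas,Liehl}.
\item[(CM)] The complex $B(\OO^k)$ is Cohen--Macaulay of dimension $k-1$ \cite[Theorem E]{CFP}.
\end{enumerate}
The next lemma is in the spirit of Vaserstein--Suslin \cite{VS}; we include a proof.

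\begin{lem}\label{sr}
The stable rank of $R$ is at most $2$.
\end{lem}

\begin{proof}
Given a unimodular row $(a,b,c)$, we must find a unimodular pair congruent to $(a,b)$ modulo $c$. We may assume $c\neq0$. Since elementary matrices lift, it suffices to carry $(a,b)$ to $(1,0)$ modulo $c$ by elementary operations. This can be checked modulo nilpotent elements, so we take $c$ squarefree and write $c=c_0c_1$ with $c_0\in\OO$ and $c_1$ primitive.

The normalization $\widetilde A$ of $A=R/c_1R$ contains $A$ with finite index and is a product of rings to which (VL) applies. Choose $0\neq m\in c_0\OO$ with $m\widetilde A\subseteq A$. Modulo its nilradical, $R/(c,m^4)$ is a product of fields and of polynomial rings in one variable over fields. We can therefore arrange that $(a,b)\equiv(1,0)$ modulo $(c,m^4)$. By (VL), the pair can now be carried to $(1,0)$ in $\widetilde A^2$ by operations with coefficients in $m^2\widetilde A\subseteq c_0A$. Lift these coefficients to $c_0R$. The resulting pair is congruent to $(1,0)$ modulo both $c_0$ and $c_1$, hence modulo $c$.
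\end{proof}

\begin{lem}\label{conseq}
\begin{enumerate}
\item $B(R^N)$ is $(N-3)$-acyclic.
\item For $N\geq3$, the group $\SL_N(R)$ is generated by elementary matrices.
\item For $N\geq4$, the group $\SL_N(R)$ is finitely presented.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{sr} and \cite[Theorem 2.6]{vdK80}, the poset of unimodular sequences in $R^N$ is $(N-3)$-connected. By (S) these are the ordered simplices of $B(R^N)$, and ordering the vertices exhibits $B(R^N)$ as a retract of that poset. This gives (1).

We have $K_i(R)=K_i(\OO)$ by \cite{Qui}, and $SK_1(\OO)=0$. So (2) follows from stability for $K_1$. For $N\geq4$, stability for $K_2$ \cite{vdK76,ST} shows that the Steinberg group $\mathrm{St}_N(R)$ is a central extension of $\SL_N(R)$ by $K_2(\OO)$, which is finitely generated \cite{Qui2,Gra}. Finally, $\mathrm{St}_N(R)$ is finitely presented for $N\geq4$ because $R$ is a finitely presented ring \cite[Theorem 3]{KM}.
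\end{proof}

\subsection{Block groups}\label{blocks}
Let $b_{ij}\in\Z\cup\{-\infty\}$ satisfy $b_{ii}=0$ and $b_{ij}+b_{jk}\leq b_{ik}$. We call
\[
G=\{g\in\GL_m(R)\mid \deg g_{ij}\leq b_{ij}\text{ for all }i,j\}
\]
a \emph{block group}. The relation $b_{ij}\geq0$ is a preorder on the indices, and $G=U(\OO)\rtimes L(\OO)$. Here $L$ is the product of the general linear groups on the equivalence classes, and $U$ is a unipotent group scheme whose coordinates are the coefficients of the remaining entries. Choose positive integers $c_i$, constant on classes, with $c_i>c_j$ whenever $i$ strictly precedes $j$. Then $\delta(u)=\diag(u^{c_i})$ is central in $L$ and scales each coordinate of $U$ by a positive power of $u$.

\begin{lem}\label{stabs}
If $\K$ has characteristic zero or $|S|>n$, then block groups are of type $\Fn{n}$.
\end{lem}

\begin{proof}
The group $L(\OO)$ is of type $\Fn{n}$ by \cite{BS,BKW}, and so are its quotients by finitely generated central subgroups. It thus suffices to find $T\leq\delta(\OO^\times)$ such that $U(\OO)\rtimes T$ is of type $\Fn{n}$.

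In characteristic zero write $\OO=\OO_0[1/u]$, where $\OO_0$ is the ring of algebraic integers of $\K$ and $u\in\OO_0$. For $T=\gera{\delta(u)}$ we obtain an ascending HNN extension of the finitely generated nilpotent group $U(\OO_0)$, which is of type $\Fn{\infty}$.

In positive characteristic take $T=\delta(\OO^\times)$ and argue as in \cite[Section 3]{Bux}. For $v\in S$, let $\OO_v\subset\K_v$ be the valuation ring and $\pi_v$ a uniformizer. The group $U(\K_v)\rtimes\gera{\delta(\pi_v)}$ is an ascending HNN extension of the compact open subgroup $U(\OO_v)$. So $U(\K_v)\rtimes\delta(\K_v^\times)$ acts properly on its Bass--Serre tree, fixing an end with Busemann function $h_v$. Since $U(\OO)$ is a cocompact lattice in $\prod_v U(\K_v)$, Dirichlet's unit theorem shows that $U(\OO)\rtimes T$ acts properly and cocompactly on the horosphere $\sum_v\deg(v)h_v=0$ in the product of these trees. This horosphere is $(|S|-2)$-connected: it is a deformation retract of the complement of the open horoball, and the product is obtained from that complement by coning off joins of $|S|$ non-empty discrete sets.
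\end{proof}

\subsection{The complex of graded bases}

\begin{dfn}\label{defY}
Let $P$ be a free $R$-module of rank $m\geq1$. A basis $(e_i)$ of $P$ and a vector $d\in\R^m$ define a \emph{degree function}
\[
x\Bigl(\sum_i f_ie_i\Bigr)=\max_i\,(\deg f_i+d_i),
\]
and we call $(e_i)$ a \emph{graded basis} for $x$. Let $\hY(P)$ be the set of all degree functions and let $Y(P)$ be its quotient by additive constants. The points with a given graded basis form an \emph{apartment} $\R^m/\R(1,\ldots,1)$, triangulated by the walls $d_i-d_j\in\Z$.
\end{dfn}

A degree function extends to an additive norm on $\K(\!(t^{-1})\!)\otimes_R P$. This identifies $Y(P)$ with a union of apartments in the Bruhat--Tits building $X$ of that vector space \cite{GI}, which is contractible of dimension $m-1$. The space $\hY(P)\cong Y(P)\times\R$ is homotopy equivalent to $Y(P)$.

Fix $x$ and put $P_{\leq a}=\{v\mid x(v)\leq a\}$ and $P_{<a}=\{v\mid x(v)<a\}$. The $\OO$-module
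\[
L_a=P_{\leq a}/(P_{<a}+tP_{\leq a-1})
\]
is free on the $e_i$ with $d_i=a$. Hence $x$ determines $d$ up to permutation. An induction on $a$ gives the following criterion.
\begin{equation}\label{crit}
\parbox{0.82\textwidth}{A family of non-zero vectors is a graded basis for $x$ if and only if, for each $a$, its members of degree $a$ map to a basis of $L_a$.}
\end{equation}
The group $\GL(P)$ acts on $Y(P)$ preserving types, and it is transitive on apartments. The stabilizer of a cell with interior point $x$ is the block group with $b_{ij}=\lfloor d_j-d_i\rfloor$.

To describe links, let $V$ be a free $\OO$-module with a flag of direct summands $F=(0=F_0\subset\dots\subset F_k=V)$. Let $\Delta(V)$ be the Tits building of $\K\otimes V$, and let
\[
\CC_\OO(V,F)\subseteq\Delta(V)
\]
be the union of the apartments given by those $\OO$-bases of $V$ that are adapted to $F$.

Now let $\sigma$ be a cell of $Y(P)$ with interior point $x$. Partition the indices into \emph{classes} $J$ according to the value of $d_i$ modulo $\Z$. There are $\dim\sigma+1$ classes, and they are cyclically ordered. For a class $J$ put $V_J=P_{\leq a}/P_{<a}$, where $a$ is large and congruent to the $d_i$ with $i\in J$. This free module has rank $|J|$ and carries the flag $F_J$ formed by the images of the $t^kP_{\leq a-k}$. Its successive quotients are the non-zero $L_{a-k}$, in order of increasing degree.

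\begin{lem}\label{link}
The link of $\sigma$ in $Y(P)$ is the join of the complexes $\CC_\OO(V_J,F_J)$.
\end{lem}

\begin{proof}
The link in $X$ is the join of the buildings $\Delta(V_J)$. A coface of $\sigma$ belongs to $Y(P)$ exactly if it lies in the apartment of a graded basis for $x$. By \eqref{crit}, the graded bases for $x$ induce precisely all choices of an adapted basis in each $V_J$.
\end{proof}

In coordinates, write $\one_I$ for the indicator vector of a set $I$ of indices. Each class $J$ determines a vertex $u$ of $\sigma$ such that $u-\one_J$ is also a vertex of $\sigma$. The summand of $V_J$ spanned by the basis vectors in $I\subsetneq J$ corresponds to the neighbour $u-\one_I$.

\section{Hemisphere complexes over rings}\label{hemi}

Let $(V,F)$ be as above, with $\rk V=m$. The \emph{type} of a subspace $W$ is the sequence of dimensions of the spaces $\gr_aW=(W\cap\K F_a)/(W\cap \K F_{a-1})$. For a set $\TT$ of types, let $\Lambda_\OO(\TT)$ be the full subcomplex of $\CC_\OO(V,F)$ on the vertices with type in $\TT$. We define $\Lambda_\K(\TT)\subseteq\Delta(V)$ likewise. Given real numbers $\mu_0,\ldots,\mu_k$, put
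\[
\varphi(W)=\mu_0+\sum_{a=1}^k\mu_a\dim\gr_aW .
\]
Two kinds of sets $\TT$ will occur.
\begin{enumerate}
\item[(H)] $\TT=\{\varphi>0\}$, where $\varphi(0)=\varphi(V)=0$ and $\mu_1\leq\dots\leq\mu_k$ are not all zero.
\item[(T)] $\TT=\{\varphi<0\}$, where $\varphi(0)<0$ and $\varphi(V)<0$.
\end{enumerate}

\begin{lem}\label{field}
In both cases $\Lambda_\K(\TT)$ is $(m-3)$-acyclic. In case {\rm(H)} we also have $\rH_{m-2}(\Lambda_\K(\TT))\neq0$.
\end{lem}

\begin{proof}
In case (H), the vector of the $\mu_a$ defines a point of the closed simplex $F$ of $\Delta(V)$. The vertices with $\varphi>0$ are those at distance greater than $\pi/2$ from this point. By Schulz's theorem \cite[Theorem B]{Schulz}, such an open hemisphere complex in a thick irreducible spherical building is spherical of full dimension and not contractible.

In case (T), add a small generic multiple of $\dim W$ to $\varphi$. This does not change $\TT$, and afterwards nested subspaces have distinct values. Remove from $\Delta(V)$ the vertices with $\varphi\geq0$, in order of decreasing value. We claim that the link of each removed vertex $W$ is null-homotopic in the remaining complex, which is spanned by the vertices of value less than $\varphi(W)$. Granting this, the reduced homology of $\Lambda_\K(\TT)$ injects into that of $\Delta(V)$, and the Solomon--Tits theorem finishes the proof.

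Choose a complement $W'$ of $W$ such that $F$ splits along $W\oplus W'$. Push the link to $W'$ along the geodesics from $W$ to $W'$. Apart from vertices of the link, the simplices met in this process only have vertices $A\oplus(B\cap W')$. Here $A\subsetneq W\subsetneq B$, and each of $A$ and $B$ is either in the link or equal to $0$ or $\K\otimes V$. Thus $\varphi(A)$ and $\varphi(B)$ are less than $\varphi(W)$, and
\[
\varphi\bigl(A\oplus(B\cap W')\bigr)=\varphi(A)+\varphi(B)-\varphi(W)<\varphi(W).\qedhere
\]
\end{proof}

\begin{pps}\label{spread}
Given $\K$ and $n$, there is a finite set of places $S_0$ with $|S_0|>n$ such that $\OO=\OS$ is admissible and has the following property for all finite $S\supseteq S_0$. For every $(V,F)$ of rank $m\leq n$ and every $\TT$ of kind {\rm(H)} or {\rm(T)}, the complex $\Lambda_\OO(\TT)$ is $(m-3)$-acyclic, and $\rH_{m-2}(\Lambda_\OO(\TT))\neq0$ in case {\rm(H)}.
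\end{pps}

\begin{proof}
Start with an admissible $\OO$ with $|S|>n$. There are only finitely many possibilities for the ranks of the $F_a$ and for $\TT$, so we may fix one of them and drop $\TT$ from the notation.

Split the flag $F$. Its stabilizer is a block group $G=U(\OO)\rtimes L(\OO)$. Let $\CC^0\subseteq\Delta(V)$ consist of the flags whose members are direct sums of subspaces of the graded pieces. Since $\OO$ is a principal ideal domain, $\CC^0$ is the union of the $L(\OO)$-translates of the standard apartment. Therefore $\CC_\OO=U(\OO)\,\CC^0$, and the same holds for every overring $\OO'=\OO[1/u]$ with $0\neq u\in\OO$. The element $\delta=\delta(u)$ of Section \ref{blocks} fixes $\CC^0$ pointwise and preserves types. Moreover $U(\OO')$ is the ascending union of the groups $\delta^{-i}U(\OO)\delta^{i}$. Hence
\begin{equation}\label{tel}
\Lambda_{\OO'}=\bigcup_{i\geq0}\delta^{-i}\Lambda_\OO,\qquad \Lambda_\K=\bigcup_{u}\Lambda_{\OO[1/u]},
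\end{equation}
and both unions are directed. In particular, if $\rH_j(\Lambda_\OO)$ vanishes, then so does $\rH_j(\Lambda_{\OO'})$. Also, $\Lambda_\OO$ is non-empty whenever $\Lambda_\K$ is.

Suppose that $\Lambda_\OO$ is $(j-1)$-acyclic, where $0\leq j\leq m-3$. The group $G$ acts cocompactly on $\Lambda_\OO$, and the cell stabilizers are conjugate to block groups. By Lemmas \ref{brown} and \ref{stabs}, the $\Z G$-module $\rH_j(\Lambda_\OO)$ is finitely generated. Its generators die in $\Lambda_\K$ by Lemma \ref{field}, hence in some $\Lambda_{\OO'}$. So the inclusion $\Lambda_\OO\subseteq\Lambda_{\OO'}$ is zero on $\rH_j$. Since $\delta$ preserves $\Lambda_{\OO'}$, the same is true for each inclusion $\delta^{-i}\Lambda_\OO\subseteq\Lambda_{\OO'}$. By \eqref{tel} we get $\rH_j(\Lambda_{\OO'})=0$. After finitely many such enlargements the complex is $(m-3)$-acyclic, and it stays so under further enlargement.

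Finally, in case (H) there is a non-zero top-dimensional cycle in $\Lambda_\K$. By \eqref{tel}, a translate of it lies in $\Lambda_\OO$.
\end{proof}

\section{Proof of Theorem \texorpdfstring{\ref{C}}{C}}\label{stab}

Put $Y_N=Y(R^N)$. We prove by induction on $q\geq0$ that $\rH_q(Y_N)=0$ for all $N\geq q+3$. Thus we assume throughout this section that
\begin{equation}\label{IH}
\rH_j(Y_m)=0\quad\text{whenever } j<q \text{ and } m\geq j+3 .
\end{equation}
We first show that $\rH_q(Y_N)$ is independent of $N\geq q+3$, and then compute the stable value.

\subsection{Some subcomplexes}
Let $P$ be free of rank $N\geq q+3$ and write $Y=Y(P)$. For a simplex $\sigma$ of $B(P)$ and a surjective linear form $\lambda\colon P\to R$, define subcomplexes of $Y$ as follows.
\begin{itemize}
\item $Y^\sigma$ consists of the points having a graded basis that contains $\sigma$.
\item $Y_\lambda$ consists of the points having a graded basis with $N-1$ members in $\ker\lambda$.
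\item If $\lambda(v)=1$ for all $v\in\sigma$, then $Y^\sigma_\lambda$ consists of the points having a graded basis that contains $\sigma$, in which all members of $\sigma$ have the same degree and all other members lie in $\ker\lambda$.
\end{itemize}
Let $\tau$ be a face of $\sigma$. Clearly $Y^\sigma\subseteq Y^\tau$. Subtracting a fixed vertex of $\tau$ from the members of $\sigma\smallsetminus\tau$ shows that $Y^\sigma_\lambda\subseteq Y^\tau_\lambda\subseteq Y_\lambda$.

\begin{lem}\label{flow}
For $|\sigma|<N$, passing to quotient degree functions gives homotopy equivalences $Y^\sigma\to Y(P/\gera{\sigma})$ and $Y^\sigma_\lambda\to Y(P/\gera{\sigma})$. Restriction gives a homotopy equivalence $Y_\lambda\to Y(\ker\lambda)$.
\end{lem}

\begin{proof}
Choose a complement $M$ of $\gera{\sigma}$, inside $\ker\lambda$ in the second case. The \emph{split part} consists of the points with a graded basis formed by $\sigma$ and a basis of $M$. It is the product of $Y(M)$ with a vector space, so it maps to $Y(P/\gera{\sigma})$ by a homotopy equivalence.

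Lowering the degrees of all members of $\sigma$ by $s\geq0$ defines a flow. It does not depend on the graded basis, because it replaces $P_{\leq a}$ by $P_{\leq a}+(P_{\leq a+s}\cap\gera{\sigma})$. It preserves the split part. Given a graded basis containing $\sigma$, we may replace its other members by their projections to $M$ once $s$ is large. So the flow moves every compact set into the split part, whose inclusion is therefore a homotopy equivalence.

For $Y_\lambda$, fix $v$ with $\lambda(v)=1$ and raise the degree of the basis vector outside $\ker\lambda$. This replaces $P_{\leq a}$ by $(P_{\leq a}\cap\ker\lambda)+P_{\leq a-s}$. Eventually that vector can be exchanged for $v$, and we conclude in the same way.
\end{proof}

Let $\lambda(v)=1$. Normalizing $v$ to have degree zero identifies $Y^v_\lambda$ with $\hY(\ker\lambda)$. We call the resulting map $\rH_q(Y(\ker\lambda))\to\rH_q(Y)$ \emph{stabilization}.

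\begin{lem}\label{trivial}
The group $\GL(P)$ fixes the image of stabilization pointwise. In particular, this image does not depend on $v$ and $\lambda$.
\end{lem}

\begin{proof}
By Lemma \ref{flow}, the image is that of $\rH_q(Y^v)$ and also that of $\rH_q(Y_\lambda)$. Automorphisms that fix $\ker\lambda$ pointwise commute with the restriction map, so they act trivially on $\rH_q(Y_\lambda)$. Automorphisms that fix $v$ and induce the identity on $P/Rv$ act trivially on $\rH_q(Y^v)$. These two families generate $\GL(P)$ by Lemma \ref{conseq}(2). Finally, $\GL(P)$ is transitive on the pairs $(v,\lambda)$.
\end{proof}

\subsection{Stability}
Consider the double complex $\bigoplus_\sigma C_*(Y^\sigma)$, where $\sigma$ runs over the simplices of $B(P)$. For a cell of $Y$ with interior point $x$, the simplices $\sigma$ with $x\in Y^\sigma$ form a subcomplex $B_x\subseteq B(P)$. By \eqref{crit}, a set of vectors is a simplex of $B_x$ exactly if their leading terms are distinct and form a simplex in the join of the complexes $B(L_a)$. That join is Cohen--Macaulay of dimension $N-1$ by (CM). So $B_x$, being a complete join over it, is $(N-2)$-connected \cite[Proposition 3.5]{HW}. It follows that the double complex computes $H_j(Y)$ for $j\leq N-2$.

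Let $T$ be the total complex obtained by replacing each $C_*(Y^\sigma)$ by the kernel of its augmentation. The quotient of the original complex by $T$ is $C_*(B(P))$. By Lemma \ref{conseq}(1),
\begin{equation}\label{TY}
H_q(T)\to\rH_q(Y)\text{ is onto, and it is bijective if }N\geq q+4 .
\end{equation}
Filter $T$ by $\dim\sigma$. An $s$-simplex contributes $\rH_j(Y^\sigma)\cong\rH_j(Y_{N-s-1})$ in total degree $s+j$. By \eqref{IH},
\begin{equation}\label{van}
\rH_j(Y^\sigma)=0\quad\text{if } j<q\text{ and } s+j\leq N-4 .
\end{equation}
Let $T_\sigma$ and $T_{\partial\sigma}$ be the subcomplexes of $T$ formed by the faces and by the proper faces of $\sigma$.

\begin{lem}\label{simplex}
The images of the groups $H_q(T_\sigma)$ with $\dim\sigma\leq q$ generate $H_q(T)$. If $N\geq q+4$, the map $\bigoplus_v\rH_q(Y^v)\to H_q(T)$ is onto, and its kernel is generated by the kernels of the maps $\bigoplus_{v\in\sigma}\rH_q(Y^v)\to H_q(T_\sigma)$ with $\dim\sigma\leq q+1$.
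\end{lem}

\begin{proof}
By \eqref{van} there are no contributions in total degree less than $q$. Hence $H_{q-1}(T_{\partial\sigma})=0$, and $H_q(T_\sigma)$ surjects onto $\rH_{q-s}(Y^\sigma)$, where $s=\dim\sigma$. Induction along the filtration gives the first claim.

If $N\geq q+4$, only vertices contribute in total degree $q$. So the $q$-th homology of each stage of the filtration, and of each $T_{\partial\sigma}$, is generated by the groups $\rH_q(Y^v)$. Attaching an $s$-simplex $\sigma$ kills the image of $\rH_{q+1-s}(Y^\sigma)$. That image comes from classes of $H_q(T_{\partial\sigma})$ which die in $H_q(T_\sigma)$.
\end{proof}

The point is now that everything supported over a single simplex can be moved into a hyperplane. Given $\sigma$ with $|\sigma|<N$, choose $\lambda$ equal to $1$ on all of $\sigma$. Replacing $Y^\tau$ by $Y^\tau_\lambda$ for each face $\tau$ of $\sigma$ gives a subcomplex of $T_\sigma$, which has the same homology by Lemma \ref{flow}. All the $Y^\tau_\lambda$ lie in $Y_\lambda$. We thus obtain a homomorphism
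\[
\rho_\sigma\colon H_q(T_\sigma)\longrightarrow\rH_q(Y_\lambda)\cong\rH_q(Y(\ker\lambda))
\]
with two properties. First, its composite with stabilization is the natural map to $\rH_q(Y)$. Second, for $v\in\sigma$, its composite with $\rH_q(Y(P/Rv))\cong\rH_q(Y^v)\to H_q(T_\sigma)$ is induced by the isomorphism $P/Rv\cong\ker\lambda$.

\begin{pps}\label{stability}
For $N\geq q+3$, the group $\GL_N(R)$ acts trivially on $\rH_q(Y_N)$, and stabilization $\rH_q(Y_N)\to\rH_q(Y_{N+1})$ is bijective.
\end{pps}

\begin{proof}
Combine \eqref{TY}, Lemmas \ref{trivial} and \ref{simplex}, and the first property of $\rho_\sigma$. They show that stabilization $\rH_q(Y_{N-1})\to\rH_q(Y_N)$ is onto and that the action on the target is trivial, for every $N\geq q+3$.

Now let $N\geq q+4$ and $H=\rH_q(Y_{N-1})$. Since $\GL_{N-1}(R)$ acts trivially on $H$, each of the groups $\rH_q(Y(P/Rv))$ and $\rH_q(Y(\ker\lambda))$ is canonically identified with $H$. Consider the summation map $\bigoplus_v\rH_q(Y^v)\to H$. By the second property, its restriction to the vertices of $\sigma$ factors through $\rho_\sigma$. By Lemma \ref{simplex} and \eqref{TY}, it descends to a map $\rH_q(Y_N)\to H$. This map is a left inverse of stabilization.
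\end{proof}

\subsection{The stable value}
Let $Z_N$ be the Borel construction for the action of $\GL_N(R)$ on $\hY(R^N)$. Adding a basis vector of degree zero gives maps $Z_N\to Z_{N+1}$; let $Z_\infty$ be the colimit. There is a fibration $\hY_\infty\to Z_\infty\to B\GL(R)$.

\begin{lem}\label{K}
The map $Z_\infty\to B\GL(R)$ is a homology isomorphism.
\end{lem}

\begin{proof}
The space $\hY(P)$ is the realization of a simplicial set. Its $p$-simplices are the chains $x_0\leq\dots\leq x_p\leq x_0+1$ of integer-valued degree functions with a common graded basis. Let $\mathcal A_p$ be the additive category of free $R$-modules equipped with such a chain, whose morphisms are the linear maps increasing none of the degrees. The groupoids of isomorphisms in the $\mathcal A_p$ form a simplicial symmetric monoidal groupoid with realization $\coprod_NZ_N$. Its $K$-theory spectrum in the sense of \cite{Segal} is the realization $|K(\mathcal A_\bullet)|$.

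Every object of $\mathcal A_p$ is a direct sum of objects of rank one. These are indexed by the $p$-simplices $\alpha$ of the simplicial line $\ell=\hY(R)$. Each has endomorphism ring $\OO$, and a non-zero morphism $\alpha\to\beta$ exists only if $\beta\leq\alpha$. So $\mathcal A_p$ is a filtered union of categories of finitely generated projective modules over triangular matrix rings with diagonal entries $\OO$. The $K$-theory of a triangular matrix ring is that of its diagonal \cite{BK}. Hence the functors $M\mapsto M\otimes_\OO\alpha$ induce equivalences
\[
(\ell_p)_+\wedge K(\OO)\longrightarrow K(\mathcal A_p),
\]
and these are compatible with the simplicial structure. Since $\ell$ is contractible, $|K(\mathcal A_\bullet)|\simeq K(\OO)$.

Forgetting the degree functions therefore induces the natural map $K(\OO)\to K(\OO[t])$, which is an equivalence because $\OO$ is regular \cite{Qui}. The lemma follows from the group completion theorem \cite{MS}.
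\end{proof}

By \eqref{IH} the fibre $\hY_\infty$ is $(q-1)$-acyclic, so we have an exact sequence
\[
H_{q+1}(Z_\infty)\to H_{q+1}(\GL(R))\to\rH_q(\hY_\infty)_{\GL(R)}\to H_q(Z_\infty)\to H_q(\GL(R)).
\]
The middle term vanishes by Lemma \ref{K}. By Proposition \ref{stability} it is isomorphic to $\rH_q(Y_N)$ for every $N\geq q+3$. This completes the induction and proves Theorem \ref{C}.\qed

\section{Proof of the main result}\label{proof}

Fix $n\geq2$, let $S_0$ be as in Proposition \ref{spread} and let $S\supseteq S_0$. Put $\Gamma=\GL_n(R)$ and $Y=Y(R^n)$. The map $\SL_n(R)\times\OO^\times\to\Gamma$ has finite kernel and cokernel, and $\OO^\times$ is finitely generated. So $\SL_n(R)$ and $\Gamma$ have the same finiteness properties.

\subsection{The height function}
Identify the standard apartment with the Euclidean space $\A=\{d\in\R^n\mid\sum_i d_i=0\}$. We denote vectors of $\R^n$ and their projections to $\A$ by the same symbols. Let $D\subset\A$ be the set of non-zero projections of vectors in $\{-1,0,1\}^n$. Define
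\[
\mathcal Z=\sum_{w\in D}[0,1]\,w,\qquad f(d)=\operatorname{dist}(d,\mathcal Z).
\]
The function $f$ is convex, proper and invariant under permutations of the coordinates. It thus defines a $\Gamma$-invariant \emph{height} on $Y$. The following property is the reason for using a zonotope; compare \cite{BGW,BKW}.

\begin{lem}\label{zono}
Let $\Pi\subset\A$ be a finite set any two points of which differ by an element of $D$. Then the minimum of $f$ on $\conv\Pi$ is attained on $\Pi$.
\end{lem}

\begin{proof}
Let $y\in\conv\Pi$, and let $z\in \mathcal Z$ be the point closest to $y$. Write $z=\sum_{w\in D}\alpha_ww$ with $0\leq\alpha_w\leq1$ and with $\sum\alpha_w$ minimal. There is some $v\in\Pi$ with $\alpha_{v-v'}=0$ for all $v'\in\Pi\smallsetminus\{v\}$. Otherwise we would find a cycle $v_1,\ldots,v_k$ in $\Pi$ with all $\alpha_{v_i-v_{i+1}}>0$. The differences $v_i-v_{i+1}$ sum to zero, so we could decrease these coefficients.

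For this $v$ we have $z+v-v'\in \mathcal Z$ for all $v'\in\Pi$. By convexity $z+v-y\in \mathcal Z$, whence $f(v)\leq\|y-z\|=f(y)$.
\end{proof}

Let $Y_{\leq c}$ and $Y_{<c}$ be the full subcomplexes on the vertices of height at most $c$ and less than $c$. The heights of vertices form a discrete unbounded set, and $\Gamma$ acts cocompactly on each $Y_{\leq c}$.

\begin{pps}\label{morse}
If $c>0$ is the height of a vertex, then $H_j(Y_{\leq c},Y_{<c})$ vanishes for $j\neq n-1$ and is non-zero for $j=n-1$.
\end{pps}

\begin{proof}
Call a cell \emph{flat} if all its vertices have height $c$. Each cell of $Y_{\leq c}$ outside $Y_{<c}$ has a unique maximal flat face. We proceed in three steps.

\underline{Step 1.} \emph{Gradients.} Let $\tau$ be flat and work in an apartment containing it. By convexity and Lemma \ref{zono}, $f$ is constant on $\tau$. For $d\in\tau$ let $p(d)$ be the difference between $d$ and its closest point in $\mathcal Z$; it is a positive multiple of the gradient of $f$ at $d$. The midpoint of $d,d'\in\tau$ has height at most $\|p(d)+p(d')\|/2$. So $p=p(d)$ does not depend on $d\in\tau$, and $p$ is orthogonal to $\tau$. As $f$ is convex and symmetric, $d_i\leq d_j$ implies $p_i\leq p_j$.

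Let $w$ be a vertex in the link of $\tau$. If $\gera{p,w-d}\geq0$, then $f(w)\geq c$ by convexity. Otherwise $f$ initially decreases along the edge from any vertex of $\tau$ to $w$, so $f(w)<c$ by Lemma \ref{zono}. Orthogonality means that $\sum_{i\in J}p_i=0$ for every class $J$ of $\tau$. In the notation following Lemma \ref{link}, we conclude for $I\subseteq J$ that
\begin{equation}\label{desc}
f(u-\one_I)<c\iff\sum_{i\in I}p_i>0 .
\end{equation}

\underline{Step 2.} \emph{A filtration.} Call a class $J$ of $\tau$ \emph{horizontal} if $p$ vanishes on $J$, and \emph{vertical} otherwise. Since $p\neq0$, some class is vertical. Put
\[
\nu(\tau)=\sum_{J\text{ vertical}}(|J|-1).
\]
The vertices of $\tau$ correspond to the gaps between cyclically consecutive classes, and deleting a vertex merges two classes. Let $\tau^{\min}$ be the face obtained by merging all consecutive horizontal classes. A face $\tau'$ of $\tau$ containing $\tau^{\min}$ has $\tau'^{\min}=\tau^{\min}$ and $\nu(\tau')=\nu(\tau)$. Every other face has $\nu(\tau')>\nu(\tau)$, because some vertical class has been merged with a neighbour.

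Let $Y[\nu]$ consist of $Y_{<c}$ and of those cells of $Y_{\leq c}$ whose maximal flat face $\tau$ has $\nu(\tau)\geq\nu$. These subcomplexes form a finite filtration from $Y_{<c}$ to $Y_{\leq c}$. The chain complex of the pair $(Y[\nu],Y[\nu+1])$ is a direct sum over the flat cells $\sigma$ with $\sigma=\sigma^{\min}$ and $\nu(\sigma)=\nu$. The summand of $\sigma$ is spanned by the cells whose maximal flat face $\tau$ has $\tau^{\min}=\sigma$.

A flat coface $\tau$ of $\sigma$ has $\tau^{\min}=\sigma$ exactly if it subdivides only horizontal classes of $\sigma$. By \eqref{desc}, neighbours of height less than $c$ occur only in vertical classes. Using Lemma \ref{link}, we see that the summand of $\sigma$ is the augmented chain complex of a join $\ast_J\Lambda_J$, shifted up by $\dim\sigma+1$. Here $\Lambda_J$ is the full subcomplex of $\CC_\OO(V_J,F_J)$ on the vertices of height less than $c$ if $J$ is vertical, and on those of height $c$ if $J$ is horizontal.

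\underline{Step 3.} \emph{The factors.} If $J$ is vertical, then \eqref{desc} and the monotonicity of $p$ show that $\Lambda_J=\Lambda_\OO(\TT)$ with $\TT$ of kind (H).

Let $J$ be horizontal. All points $u-\one_I$ with $I\subseteq J$ have height at least $c$. Let $\Pi$ consist of those of height greater than $c$, and $\Pi'$ of the others. Note that $\Pi'$ contains $u$ and $u-\one_J$. We have $f>c$ on $\conv\Pi$ by Lemma \ref{zono}, and $f\leq c$ on $\conv\Pi'$ by convexity. So there is an affine function on $\A$ that is negative on $\Pi'$ and positive on $\Pi$. Average it over the permutations of coordinates that fix $\sigma$ pointwise. Its value at $u-\one_I$ then depends only on the type of the corresponding summand of $V_J$. Thus $\Lambda_J=\Lambda_\OO(\TT)$ with $\TT$ of kind (T).

By Proposition \ref{spread}, the reduced homology of each $\Lambda_J$ is concentrated in the top degree $|J|-2$. Since there are $\dim\sigma+1$ classes, that of the join is concentrated in degree $n-\dim\sigma-2$. After the shift, this is degree $n-1$ for every $\sigma$, which proves the vanishing statement. A vertex $\sigma$ of height $c$ has a single class, which is vertical. It contributes non-trivially by the last assertion of Proposition \ref{spread}.
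\end{proof}

\subsection{The lower bound}
By Proposition \ref{morse} we have $H_j(Y,Y_{\leq0})=0$ for $j\leq n-2$. With Theorem \ref{C}, this shows that $Y_{\leq0}$ is $(n-3)$-acyclic. The group $\Gamma$ acts on it cocompactly, and the cell stabilizers are block groups. By Lemmas \ref{brown} and \ref{stabs}, $\Gamma$ is of type $\FP{n-2}$. For $n\leq3$ this is the same as type $\Fn{n-2}$. For $n\geq4$, the group is also finitely presented by Lemma \ref{conseq}(3), and hence it is of type $\Fn{n-2}$.

\subsection{The upper bound}
Suppose that $\Gamma$ is of type $\FP{n-1}$. By Lemma \ref{brown}, the $\Z\Gamma$-module $\rH_{n-2}(Y_{\leq0})$ is finitely generated. Fill its generators in the contractible building $X\supseteq Y$. We obtain a cocompact $\Gamma$-subcomplex $X'\subseteq X$ in which every reduced $(n-2)$-cycle of $Y_{\leq0}$ bounds. The vertices of $X'\cap Y$ have bounded height; let $c>0$ be the height of a vertex beyond this bound.

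By Proposition \ref{morse} we have $H_{n-2}(Y_{<c},Y_{\leq0})=0$. So a non-zero class of $H_{n-1}(Y_{\leq c},Y_{<c})$ lifts to $H_{n-1}(Y_{\leq c},Y_{\leq0})$. In other words, there is an $(n-1)$-chain $z$ in $Y$ that involves a vertex of height $c$ and has its boundary in $Y_{\leq0}$. Then $\partial z=\partial z'$ for a chain $z'$ in $X'$. Since $X$ is contractible of dimension $n-1$, it has no non-zero $(n-1)$-cycles. Hence $z=z'$, contradicting the choice of $c$.

This proves Theorem \ref{A}. Corollary \ref{B} is the case $\K=\mathbb{Q}$.\qed

\section{Concluding remarks}\label{remarks}

\subsection{}
In characteristic zero, inverting primes is needed for two reasons. One prime suffices to make the ring admissible, which gives Lemma \ref{sr}; the stable rank of $\Z[t]$ is three \cite{GMV}. The remaining primes enter only through Proposition \ref{spread}, which is a statement about finitely many explicit complexes for each $n$. A positive answer to the following question would give Corollary \ref{B} for all $N>1$.

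\begin{qst}
Is $\Lambda_{\Z}(\TT)$ always $(m-3)$-acyclic for $\TT$ of kind (H) or (T)?
\end{qst}

The equality $\phi(\SL_n(\Z[t]))=n-2$ would require, in addition, a proof of Theorem \ref{C} for $\OO=\Z$.

\subsection{}
In positive characteristic we also used $|S|>n$ to control the cell stabilizers. For $\OO=\F_q[s]$ these are in general not finitely generated, so our method says nothing about $\SL_n(\F_q[s,t])$.

\subsection{}
The Levi factor of a standard parabolic subgroup of $\GL_n(\OS[t])$ is a product of groups $\GL_{n_i}(\OS[t])$. For $S$ large, Theorem \ref{A} shows that its finiteness length is the minimum of $n_i-2$ over the blocks with $n_i\geq2$. The Levi factor is a retract, so this number bounds the finiteness length of the parabolic from above. It would be interesting to know when equality holds, in the spirit of \cite{SR}.

\subsection{}
The complex $Y$ makes sense for every root system, whereas Section \ref{stab} relies on partial bases and is specific to type $A$.

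\begin{pbl}
Let $\mathcal G$ be a universal Chevalley--Demazure group scheme of rank $r$. Decide whether $\phi(\mathcal G(\OS[t]))=r-1$ for all sufficiently large $S$.
\end{pbl}

\begin{thebibliography}{BMW10}

\bibitem[Abe91]{Abels} H. Abels, \emph{Finiteness properties of certain arithmetic groups in the function field case}, Israel J. Math. 76 (1991).

\bibitem[Abr96]{Abr} P. Abramenko, \emph{Twin buildings and applications to $S$-arithmetic groups}, Lecture Notes in Math. 1641, Springer, 1996.

\bibitem[BK86]{BK} A. J. Berrick and M. E. Keating, \emph{The $K$-theory of triangular matrix rings}, Contemp. Math. 55, Part I (1986).

\bibitem[BS76]{BS} A. Borel and J.-P. Serre, \emph{Cohomologie d'immeubles et de groupes $S$-arithm\'etiques}, Topology 15 (1976).

\bibitem[Bro87]{Brown} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987).

\bibitem[Bux04]{Bux} K.-U. Bux, \emph{Finiteness properties of soluble arithmetic groups over global function fields}, Geom. Topol. 8 (2004).

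\bibitem[BGW09]{BGW} K.-U. Bux, R. Gramlich and S. Witzel, \emph{Finiteness properties of Chevalley groups over a polynomial ring over a finite field}, preprint, 2009.

\bibitem[BKW13]{BKW} K.-U. Bux, R. K\"ohl and S. Witzel, \emph{Higher finiteness properties of reductive arithmetic groups in positive characteristic: the Rank Theorem}, Ann. of Math. 177 (2013).

\bibitem[BMW10]{BMW} K.-U. Bux, A. Mohammadi and K. Wortman, \emph{$\SL_n(\Z[t])$ is not $FP_{n-1}$}, Comment. Math. Helv. 85 (2010).

\bibitem[BW07]{BW07} K.-U. Bux and K. Wortman, \emph{Finiteness properties of arithmetic groups over function fields}, Invent. Math. 167 (2007).

\bibitem[BW11]{BW11} K.-U. Bux and K. Wortman, \emph{Connectivity properties of horospheres in Euclidean buildings and applications to finiteness properties of discrete groups}, Invent. Math. 185 (2011).

\bibitem[CFP19]{CFP} T. Church, B. Farb and A. Putman, \emph{Integrality in the Steinberg module and the top-dimensional cohomology of $\SL_n\OO_K$}, Amer. J. Math. 141 (2019).

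\bibitem[GI63]{GI} O. Goldman and N. Iwahori, \emph{The space of $\mathfrak p$-adic norms}, Acta Math. 109 (1963).

\bibitem[Gra82]{Gra} D. Grayson, \emph{Finite generation of $K$-groups of a curve over a finite field (after Daniel Quillen)}, in Lecture Notes in Math. 966, Springer, 1982.

\bibitem[GMV94]{GMV} F. Grunewald, J. Mennicke and L. Vaserstein, \emph{On the groups $\SL_2(\Z[x])$ and $\SL_2(k[x,y])$}, Israel J. Math. 86 (1994).

\bibitem[HW10]{HW} A. Hatcher and N. Wahl, \emph{Stabilization for mapping class groups of $3$-manifolds}, Duke Math. J. 155 (2010).

\bibitem[vdK76]{vdK76} W. van der Kallen, \emph{Injective stability for $K_2$}, Ann. Sci. \'Ecole Norm. Sup. 9 (1976).

\bibitem[vdK80]{vdK80} W. van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. 60 (1980).

\bibitem[KM99]{KM} S. Krsti\'c and J. McCool, \emph{Presenting $\GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999).

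\bibitem[Lie81]{Liehl} B. Liehl, \emph{On the group $\SL_2$ over orders of arithmetic type}, J. Reine Angew. Math. 323 (1981).

\bibitem[MS76]{MS} D. McDuff and G. Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. 31 (1976).

\bibitem[Qui73a]{Qui} D. Quillen, \emph{Higher algebraic $K$-theory I}, in Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Qui73b]{Qui2} D. Quillen, \emph{Finite generation of the groups $K_i$ of rings of algebraic integers}, in Lecture Notes in Math. 341, Springer, 1973.

\bibitem[RS76]{RS} U. Rehmann and C. Soul\'e, \emph{Finitely presented groups of matrices}, in Lecture Notes in Math. 551, Springer, 1976.

\bibitem[SR18]{SR} Y. Santos Rego, \emph{Presentations of parabolics in some elementary Chevalley--Demazure groups}, arXiv preprint, 2018.

\bibitem[Sch13]{Schulz} B. Schulz, \emph{Spherical subcomplexes of spherical buildings}, Geom. Topol. 17 (2013).

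\bibitem[Seg74]{Segal} G. Segal, \emph{Categories and cohomology theories}, Topology 13 (1974).

\bibitem[Ses58]{Ses} C. S. Seshadri, \emph{Triviality of vector bundles over the affine space $K^2$}, Proc. Nat. Acad. Sci. U.S.A. 44 (1958).

\bibitem[Sou79]{Soule} C. Soul\'e, \emph{Chevalley groups over polynomial rings}, in Homological group theory, London Math. Soc. Lecture Note Ser. 36, 1979.

\bibitem[Sus77]{Sus77} A. A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. 11 (1977).

\bibitem[Sus82]{Sus82} A. A. Suslin, \emph{Stability in algebraic $K$-theory}, in Lecture Notes in Math. 966, Springer, 1982.

\bibitem[ST76]{ST} A. A. Suslin and M. S. Tulenbaev, \emph{A theorem on stabilization for Milnor's $K_2$ functor}, Zap. Nauchn. Sem. LOMI 64 (1976).

\bibitem[Vas72]{Vas} L. N. Vaserstein, \emph{On the group $\SL_2$ over Dedekind rings of arithmetic type}, Math. USSR Sb. 18 (1972).

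\bibitem[VS76]{VS} L. N. Vaserstein and A. A. Suslin, \emph{Serre's problem on projective modules over polynomial rings, and algebraic $K$-theory}, Math. USSR Izv. 10 (1976).

\end{thebibliography}

\end{document}
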